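\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\ii}{{\rm i}}\newcommand{\pa}{\partial}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\sQ}{\mathsf Q}\newcommand{\sq}{\mathsf q}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}\newcommand{\sz}{\mathsf z}
\newcommand{\be}{\mathbf e}\newcommand{\one}{\mathbf 1}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

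\title{\bf Growth of Sobolev norms for gravity-capillary\\
water waves with constant vorticity:\\
almost global stability is not global}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that the flat surface is Lyapunov unstable, in every sufficiently high Sobolev norm, for the space periodic 1D gravity-capillary water waves equations with constant vorticity. For any $K$ there are smooth data of size $\e$ whose solutions reach size $K\e$ in a time polynomial in $\e^{-1}$. This holds for \emph{all} positive values of gravity, surface tension and depth and for all vorticities. It includes the non-resonant parameters, for which small solutions are known to be almost globally stable. That stability therefore cannot be extended to all times, and the regularity it requires must grow with the order of the normal form. In the proof, a background of long waves tunes a ladder of four-wave interactions among short capillary waves, and switches it on only during rare alignments of the long crests. The effective dynamics is a weak Lorentz gas, whose orbits we steer by a fixed point argument.

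\tableofcontents

\section{Introduction and main results}

Small periodic water waves do not disperse, and a basic question is whether they remain small and smooth forever. We consider a two-dimensional perfect incompressible fluid with constant vorticity $\gamma$, occupying the region $\{-\mathtt h<y<\eta(t,x)\}$, $x\in\T:=\R/2\pi\Z$, under gravity $g$ and surface tension $\kappa$. In the Zakharov-Craig-Sulem formulation \cite{CS,Wa} it evolves by
\begin{equation}\label{WW}
\left\{\begin{aligned}
\eta_t&=G(\eta)\psi+\gamma\eta\eta_x,\\
\psi_t&=-g\eta-\frac{\psi_x^2}2+\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{2(1+\eta_x^2)}
+\kappa\pa_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}+\gamma\eta\psi_x+\gamma\pa_x^{-1}G(\eta)\psi ,
\end{aligned}\right.
\end{equation}
where $G(\eta)$ is the Dirichlet-Neumann operator. The phase space is
$X^s:=H_0^{s+\frac14}(\T,\R)\times\dot H^{s-\frac14}(\T,\R)$: the function $\eta$ has zero mean and $\psi$ is defined modulo constants.

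Berti, Maspero and Murgante \cite{BMM}, extending Berti-Delort \cite{BD}, proved almost global stability for \eqref{WW}. For almost every $\kappa$ and every integer $\mathfrak n$, if $s\ge s_0(\mathfrak n)$, solutions with data of small size $\e$ in $X^s$ satisfy
\begin{equation}\label{AG}
\|(\eta,\psi)(t)\|_{X^s}\le C\e\qquad\text{for }|t|\le c\,\e^{-\mathfrak n-1}.
\end{equation}
They asked what happens at later times to solutions which do not lie on KAM tori, such as those of \cite{AB,BM,BFM}. We show that some of them become arbitrarily large.

\begin{theorem}\label{main}{\bf (Instability of the flat surface)}
There is an absolute constant $s_*$ with the following property. Let $g>0$, $\kappa>0$, $\mathtt h\in(0,+\infty]$, $\gamma\in\R$, $s\ge s_*$ and $K>1$. There is $C>0$ such that, for every $\e\in(0,1]$, system \eqref{WW} has a solution in $C^0([0,T],X^s)$, with smooth initial datum, satisfying
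\[
\|(\eta,\psi)(0)\|_{X^s}\le\e,\qquad\|(\eta,\psi)(T)\|_{X^s}\ge K\e,\qquad T\le C\e^{-3000s},
\]
and $\sup_{[0,T]}\|(\eta,\psi)\|_{X^{s-1}}\le\e$.
\end{theorem}

\begin{corollary}\label{cor}
Let $s\ge s_*$. For all the above values of the parameters:
\begin{itemize}
\item[$(i)$] there are solutions which start arbitrarily small and become arbitrarily large in $X^s$;
\item[$(ii)$] if \eqref{AG} holds for all small data in $X^s$, then $\mathfrak n+1\le3000s$.
\end{itemize}
\end{corollary}

For $(i)$ fix $\e$ and let $K$ be large. For $(ii)$ take $K$ larger than the constant in \eqref{AG} and let $\e\to0$. Some comments are in order.

\smallskip\noindent
1. {\sc Comparison with \cite{BD,BMM}.}
By Corollary \ref{cor}, the time restriction in \eqref{AG} cannot be removed, and $s_0(\mathfrak n)$ must grow at least linearly. No non-resonance condition on the parameters can change this. The numerical constants are not optimized.

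\smallskip\noindent
2. {\sc Growth of Sobolev norms.}
For semilinear equations we refer to \cite{Bo,CKSTT,GK}, and for the long time dynamics of periodic water waves to the survey \cite{Be}. The closest earlier result is due to Langella, Maspero, Murgante and Terracina \cite{LMMT}, following \cite{MM}. They obtain arbitrarily large growth for pure gravity waves in infinite depth, under the resonance condition $\gamma^2/g\in\mathbb Q\setminus\{0\}$. Their mechanism is a resonant transport term which dominates the sublinear dispersion. It is not available for $\kappa>0$: the dispersion is superlinear, and transport terms can be reduced to constant coefficients \cite{BD,Mo}. Moreover, for the parameters of \cite{BMM}, the Birkhoff normal form preserves all Sobolev norms at every order. With non-constant vorticity there is a different source of growth, in the vorticity itself \cite{Tu}.

\smallskip\noindent
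3. {\sc What remains open.}
Our solution depends on $K$. We do not construct a single unbounded orbit, and we do not decide whether small solutions can develop singularities.

\subsection*{Ideas of proof and plan of the paper}

\noindent
1. {\sc A ladder of quartets.}
Capillary waves admit resonances in which a wave absorbs two longer counter-propagating waves. We chain $n$ of them, at wave numbers of size $N\gg1$ and with amplitude $A\simeq\e N^{-s}$. On the lattice these resonances are not exact. We make them exact by adding quanta of finitely many long waves, whose actions serve as parameters.

\smallskip\noindent
2. {\sc Rare kicks.}
Exact resonance is not enough. Long waves modulate the phases of short waves (see \cite{Ph}, and \cite{TM} for the effect on resonant triads), and this spreads each interaction over many weak sidebands. The nonlinear frequency shift then destroys the resonance after a tiny transfer. We choose a sideband at the edge of the band, where phase matching occurs only if all the long crests align. The interaction thus acts by kicks separated by very long free flights. During a flight the frequency shift amplifies small changes of the actions, so that each kick can select the phases of the next one. This is a form of the anti-integrable limit \cite{AA,BT}.

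\smallskip\noindent
3. {\sc Uniform exponents.}
The number $n$ tends to infinity with $K$, while $s$ is fixed. Every loss $N^C$ must therefore have an exponent independent of $n$. This dictates the splitting of the long waves into three groups in Section \ref{s3}, and the form of the non-degeneracy Lemma \ref{trans}.

\smallskip
Part \ref{p1} contains an abstract drift theorem. Part \ref{p2} reduces \eqref{WW} to it. The appendices contain the interaction coefficients and the non-resonance conditions.

\smallskip\noindent{\bf Notation.}
The vectors $\be_j$ are those of the standard basis, $\one:=(1,\dots,1)$, and $v_j:=\sgn(j)|j|^{1/2}$. The symbols $O,o,\asymp$ refer to $N\to\infty$. Their constants may depend on everything chosen before $N$, but not on $\e$.

\part{An abstract drift theorem}\label{p1}

\section{Drift in a weak Lorentz gas}

Fix integers $n,B\ge1$ and put $m:=500B$. Consider positions $(X,\phi)\in\R^m\times\R^n$, conjugate momenta $\varpi=(Y,J)$ and, for $V\in\R^m$, the Hamiltonian
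\begin{equation}\label{KV}
\mathcal K_V:=V\cdot Y+\tfrac12\langle\sQ\varpi,\varpi\rangle+U,\qquad
U:=\sum_{i=1}^ng_i(J)\Re\big(e^{\ii\phi_i}F_i(X)\big).
\end{equation}
Here $\sQ$ and $F_i$ depend on a large parameter $N$. We assume:
\begin{itemize}
\item[(H1)] The $g_i$ are smooth, positive and independent of $N$ on a compact neighborhood $\mathcal J$ of the segment $[0,1]\one$.
\item[(H2)] $F_i=\sum_{\gamma\in\Gamma}f_i^N(\cdot-\gamma)$. The nonzero vectors of the lattice $\Gamma\subset\R^m$ have length at least $N^{1/7}$, and its covering radius is at most $N$. The function $f_i^N$ is supported in $|X|\le N^{1/100}$ and converges in the Schwartz topology to some $f_i$. Writing $X=(x,X')\in\R\times\R^{m-1}$, the function $R_i(X'):=\int f_i\,dx$ is real analytic and not identically zero.
\item[(H3)] $\sQ$ is symmetric and $\|\sQ\|\le N^B$. For every hyperplane $\Pi\subset\R^m$, the restriction of the form $\sQ$ to $\Pi\times\R^n$ has an inverse of norm at most $N^B$.
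\end{itemize}

\begin{theorem}\label{drift}{\bf (Robust drift)}
There is $C>0$ and, for large $N$, a vector $V$ with $|V|=N^{10B}$, such that the following holds with $\mathcal D:=\{|Y|\le C,\ J\in\mathcal J\}$. Let $\mathbf x_a(t)$, $a\in\R^{m+n}$, be a continuous family of $C^1$ curves with $\mathbf x_a(0)=(a;0)$, each defined up to time $N^{m+1}$ or up to its first contact with $\pa\mathcal D$. Suppose that they solve the Hamilton equations of $\mathcal K_V$ with an error at most $N^{-3m}$. Then one of them reaches $J_n=1/2$.
\end{theorem}

\begin{proof}
Put $\sigma:=N^{10B}$ and $r_0:=N^{1/50}$.

\smallskip\noindent{\sc Step 1: the kicks.}
For $b=(X',\phi)$ let $W(b,J):=\sum g_i(J)\Re(e^{\ii\phi_i}R_i(X'))$. Fix $J\in[0,1]\one$. The function
\[
\mathcal V(X'):=\max_\phi W=\sum g_i|R_i|
\]
is semiconvex, not identically zero, and vanishes at infinity. For every small $\Xi$, the function $\mathcal V-\Xi\cdot X'$ attains its maximum over a fixed large ball well inside that ball. By semiconvexity, $\nabla\mathcal V$ exists and is Lipschitz on the set of these maximum points, and it maps this set onto a ball. The zeros of the $R_i$ form a null set. By Sard's theorem there is therefore a point where all $R_i\ne0$ and $\det\nabla^2\mathcal V\neq0$.

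At this point take $\phi_i=-\arg R_i$. Then $\nabla_\phi W=0$, the matrix $\nabla^2_\phi W$ is negative definite, and its Schur complement in $\nabla_b^2W$ is $\nabla^2\mathcal V$. Hence $\nabla_bW$ is a local diffeomorphism, and at a nearby non-degenerate point $-\nabla_bW=(\Xi',c\one)$ with $c>0$. The same vector is attained at a non-degenerate point for all nearby $J$.

Cover the segment by finitely many such intervals. We obtain bounded sequences $b_k^*$ and $P_k^*\in\R^{m-1}\times\R^n$, for $k\le k_*=O(\sigma)$, with
\begin{equation}\label{design}
P_0^*=0,\qquad P^*_{k+1}=P_k^*-\sigma^{-1}\nabla_bW(b_k^*,J_k^*).
\end{equation}
Here the last component $J_k^*$ of $P_k^*$ runs along the segment from $0$ to beyond $\frac34\one$. The maps $\nabla_bW(\cdot,J_k^*)$ are uniformly locally invertible at $b_k^*$.

\smallskip\noindent{\sc Step 2: the free flights.}
We take $V=\sigma e$, with $e$ a unit vector and $|e-\be_1|\le1/\log N$. Rotate the coordinates, smoothly in $e$, so that $e$ becomes the first axis. This does not change the limits $f_i$. Split $\varpi=(\varpi_1,\varpi')$, and call $\sQ_\perp$ the block of $\sQ$ corresponding to $\varpi'$. Put $u_k:=\sigma^{-1}\sQ_\perp P_k^*$, and let $e^{(k)}$ be the direction of the $\R^m$ component of $(1,u_k)$.

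The map $e\mapsto e^{(k)}$ is $C^1$ close to the identity. Consider the set of $e$ for which some line $\R e^{(k)}$ passes within $r_0$ of a point $\gamma\in\Gamma$ with $0<|\gamma|\le2\sigma^3$. Its measure is at most
\[
C\sigma\sum_{0<|\gamma|\le2\sigma^3}(r_0/|\gamma|)^{m-1}\le C\sigma^4(r_0N^{-1/7})^{m-1}\le N^{-B}.
\]
Fix $e$ outside this set. Let $\gamma_k$ be the first nonzero lattice point within $r_0$ of the ray $\R_+e^{(k)}$. Then $|\gamma_k|>2\sigma^3$, and $|\gamma_k|\le CN^m$ by Minkowski's theorem.

No lattice point $\gamma'\neq0,\gamma_k$ lies within $r_0/3$ of the segment $[0,\gamma_k]$. Otherwise one of $\gamma'$ and $\gamma_k-\gamma'$ would lie within $r_0/3$ of its first half. That point would be within $r_0$ of the ray and would precede $\gamma_k$.

Complete $\gamma_k$ by a vector of $2\pi\Z^n$ to a vector $(L_k,\Delta_k)\in\R\times\R^{m-1+n}$ with
\begin{equation}\label{flight}
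\sigma^3\le L_k\le CN^m,\qquad|\Delta_k-L_ku_k|\le Cr_0 .
\end{equation}
Put $O_0:=0$ and $O_k:=O_{k-1}+(L_k,\Delta_k)$. Let $\Sigma_k$ be the section $x=x(O_k)-r_0/10$, with transverse coordinate $b$ measured from $O_k$.

\smallskip\noindent{\sc Step 3: broken orbits.}
Multiply the error of $\mathbf x_a$ by a cut-off function of $\min_{t'\le t}{\rm dist}(\mathbf x_a(t'),\pa\mathcal D)$, and extend it by zero. This gives a forcing term $\mathbf f_a(t)$, continuous in $(a,t)$ and bounded by $N^{-3m}$. By uniqueness for ODEs, it is enough to find $a$ such that the solution of the system forced by $\mathbf f_a$, starting at $(a;0)$, keeps its momenta within $o(1)$ of the polygon \eqref{design} and follows it to its end. For the moment we retain in $F_i$ only the bumps centered at the points $O_k$.

In unforced free flight $db/dx=\sigma^{-1}\sQ_\perp P$, where
\begin{equation}\label{defP}
P:=\frac{\varpi'+\sQ_\perp^{-1}\sQ_{\perp1}\varpi_1}{1+\sigma^{-1}(\sQ\varpi)_1}.
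\end{equation}
Our unknowns are $(b_k,P_k)_{0\le k\le k_*}$, with $P_0=0$, $b_{k_*}=0$ and otherwise
\[
|b_k-b_k^*|\le\delta,\qquad|P_k-P_k^*|\le\delta'/\sigma,
\]
for small constants $\delta'\ll\delta$. Let $a$ be the point of $\Sigma_0$ with coordinate $b_0$. Follow the forced system, and on each $\Sigma_k$ reset $(b,P)$ to $(b_k,P_k)$, keeping $\varpi_1$ and the time. Call $(\hat b_{k+1},\hat P_{k+1})$ the values on arrival at $\Sigma_{k+1}$.

Across a bump we have $\dot x=\sigma(1+O(N^{-9B}))$, and $b,J$ vary by $O(r_0N^{-9B})$. Since $\int\pa_xU\,dx=0$ for frozen $b,J$, the momentum $\varpi_1$ changes by $O(\sigma^{-1}N^{-8B})$. Thus $\varpi_1=O(N^{-8B})$ along the whole broken orbit, and $\varpi'=P+o(1)$. The change of $\varpi'$ across the bump is $-\sigma^{-1}(\nabla_bW(b_k,J_k^*)+o(1))$, and by \eqref{defP} the same holds for $P$.

The total time is $O(N^m)$. Hence the forcing changes the momenta by $O(N^{-2m})$ and the positions by $o(1)$. We obtain
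\begin{align*}
\hat P_{k+1}&=P_k-\sigma^{-1}\big(\nabla_bW(b_k,J_k^*)+\epsilon_k\big),\\
\hat b_{k+1}&=b_k-\Delta_{k+1}+\sigma^{-1}L_{k+1}\sQ_\perp\hat P_{k+1}+\epsilon_k',
\end{align*}
where $\epsilon_k,\epsilon_k'$ are continuous functions of all the unknowns and are uniformly $o(1)$.

\smallskip\noindent{\sc Conclusion.}
Consider the continuous map
\begin{align*}
b_k&\mapsto\big(\nabla_bW(\cdot,J_k^*)\big)^{-1}\big(\sigma(P_k-P_{k+1})-\epsilon_k\big),\\
P_{k+1}&\mapsto\sigma L_{k+1}^{-1}\sQ_\perp^{-1}\big(b_{k+1}-b_k+\Delta_{k+1}-\epsilon'_k\big),\qquad0\le k<k_* .
\end{align*}
By \eqref{design} the first line is $b_k^*+O(\delta')+o(1)$. By \eqref{flight} the second is $P_{k+1}^*+o(1/\sigma)$. Brouwer's theorem gives a fixed point. There $\hat P_k=P_k$ and $\hat b_k=b_k$, so the orbit is unbroken. It stays within $O(1)$ of the segments $[O_k,O_{k+1}]$, and by Step 2 it meets none of the discarded bumps.
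\end{proof}

\part{Instability of water waves}\label{p2}

\section{Hamiltonian setting and choice of the wave numbers}\label{s3}

\paragraph{Rescaling and complex coordinates.}
We look for solutions of period $2\pi/\sq$, with $\sq$ a large integer. After rescaling they are $2\pi$-periodic solutions of \eqref{WW} with parameters
\[
(\kappa,g,\gamma,\mathtt h)\ \leadsto\ \big(1,\ g\kappa^{-1}\sq^{-2},\ \gamma\kappa^{-1/2}\sq^{-3/2},\ \sq\mathtt h\big).
\]
From now on we use the rescaled parameters. As $\sq\to\infty$ they converge to those of pure capillary waves in deep water.

As in \cite{Wa} and \cite[Section 5]{BMM}, put
\[
u:=\tfrac1{\sqrt2}\Big(\mathtt M^{-1}\eta+\ii\,\mathtt M\big(\psi-\tfrac\gamma2\pa_x^{-1}\eta\big)\Big)=\sum_{j\ne0}u_j\frac{e^{\ii jx}}{\sqrt{2\pi}},\qquad
\mathtt M:=\Big(\frac{G(0)}{g+D^2+\frac{\gamma^2}4G(0)D^{-2}}\Big)^{\frac14}.
\]
Then $\dot u_j=-\ii\,\pa H/\pa\bar u_j$, where $H=\sum\Omega_j^0|u_j|^2+O(u^3)$ is the energy and
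\[
\Omega_j^0=\sqrt{j\tanh(\mathtt hj)(g+j^2)+\tfrac{\gamma^2}4\tanh^2(\mathtt hj)}+\tfrac\gamma2\tanh(\mathtt hj).
\]
The Hamiltonian is invariant under translations and under the reversing involution $u_j\mapsto\bar u_j$. Let $\|u\|_s^2:=\sum|j|^{2s}|u_j|^2$. For large $\sq$, the norm of the original solution satisfies
\begin{equation}\label{equiv}
C_1^{-1}\sq^{s-\frac34}\|u\|_s\le\|(\eta,\psi)\|_{X^s}\le C_1\sq^{s-\frac34}\|u\|_s ,
\end{equation}
with $C_1\ge1$ independent of $\sq$. We use the following known facts.
\begin{itemize}
\item[(F1)] For $\sigma\ge3$ the map $\eta\mapsto G(\eta)\in\mathcal L(H^\sigma,H^{\sigma-1})$ is analytic near $0\in H^\sigma$, and
\begin{equation}\label{shape}
dG(\eta)[\hat\eta]\psi=-G(\eta)(\mathtt B\hat\eta)-\pa_x(\mathtt V\hat\eta),\qquad
\mathtt B:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\quad\mathtt V:=\psi_x-\mathtt B\eta_x
\end{equation}
\cite{La,BMV}. For small smooth $\eta$, the operator $G(\eta)-|D|$ is smoothing, and so are its derivatives in smooth directions $\hat\eta$ \cite{BM,BBHM}.
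\item[(F2)] There is an absolute $s_1$ such that, for $s\ge s_1$, a datum in $X^s$ has a unique solution, continuous in $X^s$, as long as its $X^{s_1}$ norm remains small. See \cite{ABZ,Sch} and \cite[Sections 6 and 8]{BMM}. No non-resonance condition is needed here.
\end{itemize}

\paragraph{Capillary interactions.}
Let $T(j,q)$ be the Hessian, with respect to $|u_j|^2$ and $|u_q|^2$, of the integrable part of the quartic Birkhoff normal form of $H$. Let $T^0$ be the same kernel for pure capillary waves in deep water. These have no three-wave resonances, because $(a+b)^{3/2}>a^{3/2}+b^{3/2}$ for $a,b>0$.

Given $\sx,\sy>0$, there is by monotonicity a unique $\sz=\sz(\sx,\sy)\in(0,\sy)$, analytic in $(\sx,\sy)$, such that
\begin{equation}\label{quartet}
\sx'=\sx+\sy-\sz,\qquad\sx'^{\,3/2}=\sx^{3/2}+\sy^{3/2}+\sz^{3/2}.
\end{equation}
This is a resonance in which the wave numbers $\sx,\sy,-\sz$ merge into $\sx'$. The next lemma is proved in Appendix \ref{appA}.

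\begin{lemma}\label{coeff}{\bf (Interaction coefficients)}
$(i)$ For $|q|\le|j|$ and $q\ne j$,
\[
T^0(j,q)=\frac{|jq|^{3/2}}{8\pi}\Upsilon\Big(\frac{v_q}{v_j}\Big),\qquad T^0(j,j)=\frac{|j|^3}{16\pi}\Upsilon(1),
\]
where
\[
\Upsilon(t):=-3+4t+2t^2-2t^4-\frac{4(1+t^2)}{3-2t+3t^2}+\frac{4(1-t)^2(1+t)^4}{3+4t+2t^2}.
\]
In particular $\Upsilon(0)=-3$ and $\Upsilon(1)=-1$.

$(ii)$ The Taylor coefficients $\Upsilon_k$ of $\Upsilon$ at $0$ are nonzero for all $k\ne5$.

$(iii)$ The normal form coefficient of the resonance \eqref{quartet} is nonzero if $\sy/\sx$ is small.
\end{lemma}

A \emph{ladder} is a sequence of solutions $(\sx,\sy,\sz,\sx')=(\sx_{i-1},\sy_i,\sz_i,\sx_i)$ of \eqref{quartet}, $1\le i\le n$. Its resonance vectors are
\[
k_i:=\be_{\sx_i}-\be_{\sx_{i-1}}-\be_{\sy_i}-\be_{-\sz_i}.
\]

\begin{lemma}\label{ladder}{\bf (The ladder)}
For $s\ge1$ and $K>1$ there is a ladder with $\sy_i<1<\sx_0$, and with all the numbers $\sx_i,\sy_i,\sz_i$ distinct, such that:
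\begin{itemize}
\item[$(i)$] $\sx_n^{2s}>16C_1^4K^2\Sigma$, where $\Sigma:=2\sx_0^{2s}+4n+1$;
\item[$(ii)$] the normal form coefficient of each step is nonzero;
\item[$(iii)$] the matrix $Q:=(\langle T^0k_i,k_l\rangle)_{i,l}$ is invertible;
\item[$(iv)$] at each step $\pa_\sy\sz$ is rational and $\pa_\sy^2\sz\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\sx_0$ large and $\sy_i\in(\frac12,1)$. Then $(ii)$ holds. Also $\sx_n^{3/2}\ge n/3$, which gives $(i)$ for large $n$.

Choose an open box of vectors $(\sy_i)$ on which all the numbers are distinct. On this box $\det Q$ is given by a fixed expression in $\Upsilon$. Since $\Upsilon$ has no real poles, this expression is analytic on all of $(0,1)^n$. Let $(\sy_i)\to0$ along a ray. The entries involving $\sy_i$ or $\sz_i$ tend to zero, and the block of the $\sx_i$ tends to $\frac{\sx_0^3}{8\pi}(\frac12{\rm Id}-\one\one^\top)$. So the expression for $Q$ tends to a positive multiple of the Gram matrix of the independent vectors $\be_i-\be_{i-1}$. Hence $\det Q\ne0$ on a smaller box.

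Finally $\pa_\sy\sz=(\sqrt{\sx'}-\sqrt\sy)/(\sqrt{\sx'}+\sqrt\sz)$ is less than $1$ and tends to $1$ as $\sy\to0$. It is thus a non-constant analytic function of $\sy$, and $(iv)$ is achieved by choosing $\sy_1,\dots,\sy_n$ in turn.
\end{proof}

\paragraph{Choice of the parameters.}
Let $C_0$ be a large absolute integer, fixed in Section \ref{s7}, and let $s\ge s_*(C_0)$. Put
\begin{equation}\label{param}
\begin{gathered}
r:=1000C_0,\quad\bar k:=3r+5,\quad M:=\lfloor s/C_0\rfloor\ge100r,\quad R:=10^6\lceil s\rceil,\\
f:=100M,\quad B:=20M,\quad m:=500B,\quad d:=f+m+2 .
\end{gathered}
\end{equation}
We then choose, in this order, the ladder, the long waves, $\sq$ and $N$.

The long waves form a set of primes $\cP=\cS\cup\cT\cup\cE$, divided into three groups:
\begin{itemize}
\item $d$ \emph{strong} modes $\cS$, of amplitude $\rho:=N^{-1/1000}$, which produce the kicks;
\item $n$ \emph{tuning} modes $\cT=\{t_1,\dots,t_n\}$, of amplitude $\rho_1:=N^{-M}$, one for each step;
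\item \emph{extra} modes $\cE$, of amplitude $\rho_1$, whose actions are free parameters.
\end{itemize}
We write $\ell\cdot p:=\sum\ell_pp$ and $k\cdot j:=\sum k_jj$.

\begin{lemma}\label{long}{\bf (The long waves)}
The set $\cP$ can be chosen so that:
\begin{itemize}
\item[\rm(L1)] $\ell\cdot p\ne0$ for all $\ell\in\Z^\cP$ with $0<|\ell|_1\le2R$;
\item[\rm(L2)] $(T^0(p,q))_{p,q\in\cS}$ is invertible, and positive definite on the hyperplane orthogonal to $(p^{3/2})_{p\in\cS}$;
\item[\rm(L3)] for every set $\mathcal Z$ of at most $r$ nonzero integers, the functions $T^0(j,q)$, $j\in\cS\cup\cT\cup\mathcal Z$, and $q^{(3+k)/2}$, $0\le k\le\bar k$, are linearly independent as functions of $q\in\cE$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the ratios of consecutive primes very large, with $\cE$ on top. Then (L1) holds. The matrix $8\pi(pq)^{-3/2}T^0(p,q)$ is close to $\frac52{\rm Id}-3\one\one^\top$, which gives (L2).

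On an interval of $q$ containing none of the $|j|$, a linear combination as in (L3) is a rational function of $\sqrt q$, of degree bounded in terms of $r,d,n$. If $|\cE|$ is large enough, a combination vanishing on $\cE$ must vanish identically on one such interval. The term with index $j$ has a pole at $\sqrt q=v_j(1+2\sqrt2\,\ii)/3$, and no other term has a pole there. So all the coefficients vanish.
\end{proof}

We call \emph{negligible} a quantity which is $O(N^{-20s})$, together with its first twenty derivatives in $x$ and in the angles. We write $O_*(a)$ for $O(N^{CM}a)$, where $C$ is an absolute constant \emph{independent of $C_0$, $s$ and $n$}.

\section{Reduction to constant coefficients near the long waves}

Split $u=(\zeta,z)$, with $\zeta=(u_p)_{p\in\cP}$ and $\zeta_p=\sqrt{I_p}e^{\ii\theta_p}$. By (L1), a translation invariant polynomial in $\zeta,\bar\zeta$ of degree at most $R$ depends only on $I$. We combine a weak Birkhoff normal form, as in \cite{BBM}, with a finite order version of the reductions in \cite{AB,BM}.

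\begin{proposition}\label{red}{\bf (Reduction)}
For large $\sq$ and small $\zeta$ the following holds.
\begin{itemize}
\item[$(i)$] There is an analytic symplectic map $\Phi$, tangent to the identity and involving only finitely many modes, such that
\[
H\circ\Phi=h(I)+K_2(\zeta)[z]+K_3(\zeta)[z]+K_4(\zeta)[z]+O(z^5)+O(|\zeta|^{R+1}).
\]
Here $h$ is a polynomial and $K_l$ has degree $l$ in $z$. We put $\omega_p(I)=\Omega_p(I):=\pa_{I_p}h$.
\item[$(ii)$] There are linear symplectic maps $S(\zeta)$ such that, for all $\sigma$, $\|S^{\pm1}\|_{H^\sigma\to H^\sigma}\le1+C_\sigma|\zeta|$ and $\pa_\zeta^\alpha S:H^{\sigma+|\alpha|}\to H^\sigma$ is bounded. Along $\dot\theta=-\omega(I)$, the substitution $z=S(\zeta)Z$ transforms the linear system generated by $K_2$ into
\[
\dot Z_j=-\ii\,\Omega_j(I)Z_j,\qquad j\notin\cP,
\]
up to a remainder. The remainder and its first two $\zeta$-derivatives are $O(|\zeta|^{R-1})$ in $\mathcal L(H^\sigma,H^{\sigma-4})$.
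\item[$(iii)$] The $\Omega_j$ are real polynomials in $I$. Coefficient by coefficient, as $j\to\pm\infty$,
\begin{equation}\label{exp}
\Omega_j(I)\sim\sgn(j)\sum_{k\ge0}c_k(I)v_j^{3-k},\qquad c_5\equiv0,
\end{equation}
with the same $c_k$ for both signs of $j$. Moreover $\pa_{I_q}\Omega_j(0)=T(j,q)$. As $\sq\to\infty$ this kernel converges to $T^0(j,q)$, and so does its expansion in $j$, with uniformly bounded remainders.
\end{itemize}
The maps $\Phi$ and $S$ respect translations and the reversing involution.
\end{proposition}

\begin{proof}
$(i)$ By Lemma \ref{low} we can remove, degree by degree, the monomials which are linear in $z$ and have degree at most $R$ in $\zeta$. By conservation of momentum they involve only wave numbers $|j|\le R\max\cP$.

$(ii)$ Let $\mathcal L(\zeta)$ be the linear vector field of $K_2(\zeta)$. Up to a finite rank operator, it is the linearization of \eqref{WW} at the trigonometric polynomial $\Phi(\zeta,0)$. Say that an operator has \emph{order} $\mathsf m$ if it shifts wave numbers by a bounded amount, and its entries have asymptotic expansions in the powers $|j|^{\mathsf m-k/2}$ as $j\to\pm\infty$. By (F1), the Taylor coefficients of $\mathcal L$ in $\zeta$ are $2\times2$ matrices of order $3/2$, acting on $(z,\bar z)$.

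We conjugate successively by maps $\exp\mathcal F(\zeta)$, with $\mathcal F$ Hamiltonian and homogeneous of degree $1,\dots,R$ in $\zeta$. First we remove the terms coupling $z$ with $\bar z$. By Lemma \ref{low} the divisors have size $|j|^{3/2}$, so these generators have order $0$.

Then we remove the angle dependent terms which map $z$ to $z$. By (L1) they shift the wave number by a nonzero amount. The divisors have size $|j|^{1/2}$, so these generators are skew-adjoint of order $1$. Their flows are bounded on every $H^\sigma$, by commuting with $|D|^\sigma$. A commutator of scalar operators of orders $1$ and $3/2$ has order $3/2$.

In both stages, therefore, every term of the Lie expansions has order $3/2$. The integral remainders are such terms, of degree larger than $R$, conjugated by bounded flows. Each $\zeta$-derivative of a flow loses at most one derivative, by Duhamel's formula. This proves $(ii)$. It also proves the existence of expansions \eqref{exp}, a priori with different coefficients for the two signs.

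$(iii)$ The part of $\Omega_j$ which is linear in $I$ is computed by the formula for the quartic Birkhoff normal form. That formula involves only three-wave divisors, which do not vanish in the limit $\sq\to\infty$. This gives the statements about $T$.

For the two remaining identities we work as $j\to+\infty$, modulo degree $R+1$. We use the algebra of formal symbols generated by the $\zeta_pe^{\ii px}$, their conjugates, and Laurent series in $1/v$, where $v=\sqrt j$. In this algebra $G(\eta)=D$. By \eqref{shape}, the linearization $\mathcal L_0$ of \eqref{WW} in the variables $(\eta,\psi)$ is then a matrix of \emph{differential} operators. We have constructed a matrix $\mathsf S$ which conjugates $\pa_t-\mathcal L_0$ to $\pa_t-\mathsf D$, where
\[
\mathsf D=-\ii\operatorname{diag}(f_+,f_-),\qquad f_+(v)=\Omega_j,\quad f_-(v)=-\Omega_{-j}.
\]
After right multiplication by the scalar $\mathtt M^{-1}$, the entries of $\mathsf S$ belong to the algebra.

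The automorphism $\iota:v\mapsto-v$ fixes $\mathcal L_0$, and at $\zeta=0$ it exchanges the columns of $\mathsf S$. So $\mathsf Z:=\mathsf S^{-1}\iota(\mathsf S)$ solves $\pa_t\mathsf Z=\mathsf D\mathsf Z-\mathsf Z\iota(\mathsf D)$. The $x$-average of $\mathsf Z$ depends only on $I$, and its off-diagonal entries are $1+O(I)$. Averaging the equation gives $f_-(v)=f_+(-v)$. Thus the two signs have the same coefficients.

Define the residue of a matrix symbol as the coefficient of $j^{-1}$ in the $x$-average of its trace. It vanishes on commutators, since a difference $c(j+l)-c(j)$ has no term $j^{-1}$. It vanishes on time derivatives, since averages depend only on $I$. It is therefore unchanged by each of our conjugations. The residue of $\mathcal L_0$ is zero, and that of $\mathsf D$ is $-2\ii c_5$.
\end{proof}

A \emph{profile} is a polynomial of degree at most $R$ in the $\zeta_pe^{\ii px}$ and their conjugates, with coefficients bounded in $N$. For fixed $I$ it is a function of $\theta+px$. Its $x$-average is independent of $\theta$, by (L1). Let $e_j(\zeta)$ be the image under $S(\zeta)$ of the $j$-th basis vector of the complexified phase space.

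\begin{lemma}\label{wkb}{\bf (Short waves on long waves)}
If $|j|\asymp N$ and $|\zeta|=O(\rho)$ then, up to negligible terms,
\[
e_j=e^{\ii(jx+\Theta_j)}\mathbf a_j,\qquad\Theta_j=j\beta+|j|^{1/2}\alpha^{\sgn j}.
\]
Here $\mathbf a_j$ is a vector of profiles. The profiles $\beta,\alpha^\pm$ are real, odd in $\theta+px$ and independent of $j$, and
\[
\beta=O(|\zeta|^2),\qquad\alpha^\pm=-\sum_pa_p\Im(\zeta_pe^{\ii px})+O(|\zeta|^2),\qquad a_p>0 .
\]
\end{lemma}

\begin{proof}
The flows of order one act first on the basis vector. On each half line their generators have symbol $\ii(f_1k+f_{1/2}|k|^{1/2})$ plus order zero, with $f_1,f_{1/2}$ real. Insert the ansatz in the equation of such a flow. Orders $|j|$ and $|j|^{1/2}$ give real linear transport equations for $\beta$ and $\alpha$. The lower orders give linear transport equations for the expansion of the amplitude in $|j|^{-1/2}$. The error has arbitrarily high order, because the flow is bounded. The flows of order zero change only the amplitude. Taylor expansion in $\zeta$ costs $O(N\rho^{R+1})$, and oddness follows from reversibility.

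The function $e^{-\ii\Omega_jt}e_j$ solves the linearized equations up to negligible terms. Hence, modulo degree $R+1$, it satisfies their eikonal equation
\[
\pa_t\Theta_j+(1+\eta_x^2)^{-3/4}|j+\pa_x\Theta_j|^{3/2}+(\mathtt V-\gamma\eta)(j+\pa_x\Theta_j)=\Omega_j+O(|j|^{1/2}).
\]
At order $|j|^{3/2}$ this says that $1+\beta_x$ is proportional to $\sqrt{1+\eta_x^2}$. So $\beta$ is the same for both signs of $j$ and vanishes to second order. At order $|j|$, the part linear in $\zeta$ gives $\alpha_x^\pm=-\frac23(\psi_x-\gamma\eta)$. The rescaled vorticity is small, so $a_p>0$.
\end{proof}

\section{Tuning the resonances}

We now choose the actions $\xi$ of the long waves, and integers $j_i,j_i^+,j_i^-$ close to $N\sx_i,N\sy_i,-N\sz_i$. These $3n+1$ wave numbers are called \emph{active}. We keep the name $k_i$ for the corresponding resonance vectors. Define the odd function
\[
\Psi_i:=\sum_j(k_i)_j\Theta_j\quad\text{on }\T^\cS,
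\]
evaluated at $I_p=\xi_p$ for $p\in\cS$ and at $\zeta_p=0$ otherwise. When paired with vectors of $\R^\cS$, the letter $p$ stands for $(p)_{p\in\cS}$.

\begin{proposition}\label{tune}{\bf (Tuning)}
For large $N$ there are $\xi$, active wave numbers, vectors $\ell_i\in\Z^\cS$ and a subspace $F\subset\R^\cS$ with the following properties, all frequencies being evaluated at $\xi$. Put $E:=F^\perp$, $\Lambda:=E\cap\Z^\cS$ and $\hat\ell_i:=\ell_i+\be_{t_i}$.
\begin{itemize}
\item[$(i)$] $\xi_p/\rho^2\to1$ on $\cS$ and $\xi_p/\rho_1^2\to1$ on $\cT\cup\cE$. The active wave numbers divided by $N$ converge to the ladder.
\item[$(ii)$] $F$ is rational of dimension $f+2$, contains $p$ and $\omega_\cS$, and converges as $N\to\infty$. The lattice $F\cap\Z^\cS$ has covolume $O(\rho^{-3})$.
\item[$(iii)$] $\hat\ell_i\cdot p+k_i\cdot j=0$ and $D_i:=\hat\ell_i\cdot\omega+k_i\cdot\Omega=0$. Moreover
\begin{equation}\label{edge}
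|\ell_i-\nabla\Psi_i(0)|\le N^{1/7},\qquad p\cdot(\ell_i-\nabla\Psi_i(0))=O(1).
\end{equation}
\item[$(iv)$] Let $\ell\in\Z^\cP$ satisfy $|\ell_\cS|_\infty\le2N^{11}$ and $|\ell_{\cT\cup\cE}|_1\le r/5$. Let $k$ be an integer vector supported on $\{j\notin\cP:|j|\le N^{10}\}$ with $|k|_1\le4$. Then
\[
|\ell\cdot\omega+k\cdot\Omega|\ge N^{-25m},
\]
unless $(\ell,k)$ equals $0$ or some $\pm(\hat\ell_i,k_i)$ modulo $\Lambda$.
\end{itemize}
\end{proposition}

\begin{proof}
{\sc Step 1: the strong frequencies.}
Start from the actions $\rho^2$ on $\cS$ and $\rho_1^2$ elsewhere. Let $\mathsf H:=\lceil\rho^{-3}\rceil$, and let $\mathbf n\in\Z^\cS$ be nearest to $\mathsf H\omega_\cS$. Number the strong modes $1,\dots,d$. By (L2), a change $O(\rho^3)$ of their actions achieves
\[
\omega_\cS=\mathbf n/\mathsf H+\sum_{b=1}^fN^{-b/20}\be_b .
\]
Then $F:=\operatorname{span}(p,\mathbf n,\be_1,\dots,\be_f)$ satisfies $(ii)$.

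\smallskip\noindent{\sc Step 2: the active wave numbers.}
We achieve, by induction on $i$ and starting from $j_0:=\lfloor N\sx_0\rfloor$,
\begin{equation}\label{coarse}
k_i\cdot j+p\cdot\nabla\Psi_i(0)=O(1),\qquad k_i\cdot\Omega+\omega_\cS\cdot\nabla\Psi_i(0)=O(1).
\end{equation}
Treat $j_i^\pm$ as real variables, and replace $\Omega_j$ by the first four terms of \eqref{exp}. Fix $\mathsf o:=k_i\cdot j$ with $|\mathsf o|\le N^{1/2}$; this determines $j_i$. The second expression in \eqref{coarse} vanishes on a curve $j_i^-=\mathcal C_{\mathsf o}(j_i^+)$. After division by $N$ this curve converges smoothly to the graph of $-\sz(\sx_{i-1},\cdot)$.

By Lemma \ref{ladder}$(iv)$, the curve has a point with the limiting rational slope $a/b$, where $|\mathcal C_{\mathsf o}''|\asymp N^{-1}$. This point is a Lipschitz function of $\mathsf o$. Evaluated there, the first expression in \eqref{coarse} is Lipschitz in $\mathsf o$. It changes sign, since $\nabla\Psi_i(0)=O(\rho N^{1/2})$. Choose an integer $\mathsf o$ for which it is $O(1)$.

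Now let $j_i^+$ run through the multiples of $b$ within $CN^{1/2}$ of that point. The function $\mathcal C_{\mathsf o}(j_i^+)-aj_i^+/b$ varies by more than $1$, in steps $O(N^{-1/2})$. So at one of these multiples $\mathcal C_{\mathsf o}(j_i^+)$ is within $O(N^{-1/2})$ of an integer $j_i^-$. The two expressions in \eqref{coarse} have gradients $O(N^{-1/2})$ and $O(N^{1/2})$ in $j_i^\pm$, and \eqref{coarse} follows.

\smallskip\noindent{\sc Step 3: the sidebands.}
Since the strong modes are coprime, there is $\ell_i=\nabla\Psi_i(0)+O(1)$ satisfying the momentum relation in $(iii)$. For this choice $D_i=O(1)$.

For $b\le f$, let $\mathbf v_b\in\Z^\cS$ be the vector product of the restrictions of $p$ and $\mathbf n$ to the coordinates $b,d-1,d$. Then $|\mathbf v_b|=O(\mathsf H)$, $\mathbf v_b\cdot p=0$ and $\mathbf v_b\cdot\omega_\cS=\Delta N^{-b/20}$, where $|\Delta|\asymp\mathsf H$. Add to $\ell_i$ suitable multiples of $\mathbf v_1,\dots,\mathbf v_f$ in turn, each with coefficient $O(N^{1/20})$. This gives $D_i=O(\mathsf HN^{-5M})$, and \eqref{edge} holds with room to spare.

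\smallskip\noindent{\sc Step 4: the extra actions.}
From now on we vary only $\xi_\cE$. By Lemma \ref{trans}$(i)$ and \eqref{var}, the differential of $(\omega_\cS,D_1,\dots,D_n)$ has a right inverse of norm $O(N)$. All the functions in $(iii)$ and $(iv)$ have second derivatives $O(N^{15})$. So the conditions $\omega_\cS\in F$ and $D_i=0$ define a manifold $\mathcal M$ which passes within $N^{-4M}$ of the present point. It is a graph over a ball of radius $N^{-3M}$ of its tangent space, and $(i)$--$(iii)$ hold on it.

Let $(\ell,k)$ be as in $(iv)$. Subtracting $\sum\ell_{t_i}D_i$, we have on $\mathcal M$
\[
\ell\cdot\omega+k\cdot\Omega=\ell'\cdot\omega_\cS+\nu\cdot\Omega,\qquad
\ell':=\ell_\cS-\sum\ell_{t_i}\ell_i,\quad\nu:=k+\ell_\cE-\sum\ell_{t_i}k_i,
\]
with $|\nu|_1\le r$. There are three cases.
\begin{itemize}
\item If $\nu\ne0$, Lemma \ref{trans}$(ii)$ gives a unit tangent direction with derivative at least $cN^{-15r}\ge N^{-M}$.
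\item If $\nu=0$ and $\ell'\notin\Lambda$, then $\ell'$ has a nonzero integer product with one of $p,\mathbf n,\be_b$. Move $\omega_\cS$ along that vector, keeping the $D_i$ fixed. The derivative is again at least $N^{-M}$.
\item If $\nu=0$ and $\ell'\in\Lambda$, then $\ell_\cE=0$ and $k=\sum\ell_{t_i}k_i$. The modes $j_i^\pm$ belong to one step only, so $|k|_1\ge2|\ell_\cT|_1+2$ whenever $\ell_\cT\ne0$. Hence $(\ell,k)$ is one of the exceptions in $(iv)$.
\end{itemize}
In the first two cases, the inequality in $(iv)$ fails on a fraction $O(N^{4M-25m})$ of $\mathcal M$. There are $O(N^{11d+40})=O(N^{24m})$ pairs $(\ell,k)$. So some point of $\mathcal M$ satisfies all the inequalities.
\end{proof}

\section{Resonant Birkhoff normal form}

We introduce coordinates $(\theta,y,Z)$ by
\[
z=S(\sqrt\xi e^{\ii\theta})Z,\qquad I=\xi+y+\mathfrak q(\theta)[Z].
\]
Here $\mathfrak q_p$ is the quadratic Hamiltonian of $S^{-1}\pa_{\theta_p}S$, with the sign which makes this map symplectic. Give $y$ degree two and $Z$ degree one. By Proposition \ref{red}, up to a constant and to negligible terms, the Hamiltonian is $\cH_2+\cH_3+\cH_4+\cH_{\ge5}$, where
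\begin{gather*}
\cH_2=\omega\cdot y+\sum\Omega_j|Z_j|^2,\qquad\cH_3=K_3[SZ],\\
\cH_4=\tfrac12\langle h''(y+\mathfrak q),y+\mathfrak q\rangle+(y+\mathfrak q)\cdot\pa_IK_2[SZ]+K_4[SZ].
\end{gather*}
The expansion is valid for $|y|+\|Z\|_{10}^2\ll\rho_1^2$, with constants $O_*(1)$.

In $\cH_3$ and $\cH_4$ we retain only the modes $|j|\le N^{10}$. Each $\zeta$-derivative of a coefficient then costs a factor $O(N^{10})$. Hence the harmonics with $|\ell_\cS|_\infty>N^{11}$ are negligible. By Taylor expansion in $\zeta_{\cT\cup\cE}$, those with $|\ell_{\cT\cup\cE}|_1>r/10$ are $O_*((N^{10}\rho_1)^{r/10})$, which is also negligible. We discard both kinds. There remain $O_*(1)$ monomials, with coefficients $O_*(1)$.

We perform two Birkhoff steps on this finite dimensional Hamiltonian. By Proposition \ref{tune}$(iv)$ the generators $\chi_3,\chi_4$ have coefficients $O_*(1)$. They remove $\cH_3$, and replace $\cH_4$ by the resonant part $\cN_4$ of $\cH_4+\frac12\{\cH_3,\chi_3\}$. Resonant means that $(\ell,k)$ is one of the exceptions in $(iv)$. In particular $\cN_4$ depends on the inactive variables $Z_j$ only through $|Z_j|^2$.

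Put $\lambda:=(\rho N^{1/2})^{1/3}$, and let $\Pi_E$ be the orthogonal projection on $E$. We identify $E$ with $\R^m$ by isometries which converge as $N\to\infty$. In $Z^{k_i}$, negative exponents denote conjugates.

\begin{proposition}\label{nf}{\bf (Effective Hamiltonian)}
When the inactive variables vanish we have, up to negligible terms,
\[
\cN_4=\tfrac12\big\langle\mathsf T(y,|Z|^2),(y,|Z|^2)\big\rangle
+\mu\sum_{i=1}^n\Re\big(Z^{k_i}e^{\ii\hat\ell_i\cdot\theta}F_i(\lambda\Pi_E\theta_\cS)\big).
\]
Here $N^{-18M}\le\mu\le1$, the $F_i$ satisfy {\rm(H2)}, and $\mathsf T$ is a constant matrix with
\[
\mathsf T_{pq}=\pa_{I_p}\pa_{I_q}h,\qquad\mathsf T_{jp}=\pa_{I_p}\Omega_j,\qquad\mathsf T_{jj'}=T^0(j,j')+o(N^3)
\]
for $p,q\in\cP$ and active $j,j'$.
\end{proposition}

\begin{proof}
All equalities below hold up to negligible terms.

\smallskip\noindent{\sc Step 1: a calculus of waves.}
A \emph{wave of index $k$} is a profile multiplied by $\exp\big(\ii\sum k_j(jx+\Theta_j)\big)$, with the sum over the active $j$. Products of waves are waves.

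Suppose that $|k\cdot j|\asymp N$. The integral of such a wave is negligible. A Fourier multiplier of order $\mathsf m$ maps it to $N^{\mathsf m}$ times a wave of the same index, by the usual expansion of the symbol about the local wave number. By (F1), $G(\eta)$ at the base point acts on it as $|D|$. Waves of index zero are profiles, and these operators map profiles to profiles.

In a monomial $Z^{\pm k_i}$ or $|Z_j|^2|Z_{j'}|^2$, each proper sub-product either has index zero or satisfies $|k\cdot j|\asymp N$. Indeed the numbers in the ladder are distinct.

By \eqref{shape}, the $l$-th derivative of $G(\eta)\psi$ in $\eta$ is built from products and from $l+1$ operators $G(\eta)$ or $\pa_x$, one of which acts directly on $\psi$. The $\eta$ and $\psi$ components of $e_j$ have size $N^{-1/4}$ and $N^{1/4}$. Consequently the $l$-th derivative of $H$, evaluated on $l$ short waves, is $N^{3l/4}$ times the integral of a wave. The map $\Phi$ does not affect short waves. Each profile equals its value at $\zeta=0$ up to $O(\rho)$, and that value is given by the same computation on the flat surface.

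\smallskip\noindent{\sc Step 2: the terms containing $y$ or $\mathfrak q$.}
Proposition \ref{red}$(ii)$ says that $K_2[SZ]+\omega\cdot\mathfrak q=\sum\Omega_j|Z_j|^2$ for every $\xi$. Differentiate in $\xi_p$. The variation of $S$ contributes a Poisson bracket with $\cH_2$, which has no resonant part. So the resonant part of $\pa_{I_p}K_2[SZ]+(h''\mathfrak q)_p$ is $\sum\pa_{I_p}\Omega_j|Z_j|^2$. This gives $\mathsf T_{jp}$.

By Step 1, on the active modes $\mathfrak q$ and $\pa_IK_2[SZ]$ are combinations of the $|Z_j|^2$ with coefficients independent of $\theta$. Those of $\mathfrak q$ are $O(N)$. Those of $\pa_IK_2[SZ]$ are then $O(N^{3/2})$, by the previous identity. These terms contribute $O(N^{5/2})$ to $\mathsf T_{jj'}$, and nothing to the coefficient of $Z^{k_i}$.

\smallskip\noindent{\sc Step 3: the bracket.}
The term $\frac12\{\cH_3,\chi_3\}$ is one half of the differential of $K_3$ in the direction of the second order response. The response solves the linear equation generated by $K_2$, with the source produced by $K_3$ from two active waves. Let $k$ be the index of this source.

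If $k\ne0$, the source is $N^{9/4}$ times a wave. We look for a wave of the same index and solve degree by degree in $\zeta$. At each degree we invert the flat symbol at wave number $k\cdot j+O(1)$. Its inverse is $O(N^{-3/2})$, since there are no capillary three-wave resonances. The terms of positive degree in $\zeta$ have coefficients $O(N^{3/2})$. So the response is $N^{3/4}$ times a wave.

If $k=0$, the source is a multiple of a profile, and thus involves only bounded wave numbers. Tested against these, it is the derivative of $d^2H[e_j,\bar e_j]$ in a smooth direction. By (F1) it is $N^{3/2}$ times a profile. This profile vanishes at $\zeta=0$, because the phase space has no zero mode. By Lemma \ref{low} the response has the same form. Its contribution to $\mathsf T_{jj'}$ is a constant $O(\rho^2N^3)$.

These responses agree with those given by $\chi_3$. Indeed, in the variables $Z$ the linear equation is diagonal, with inverse $O_*(1)$ on the retained harmonics.

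It follows that the coefficient of $|Z_j|^2|Z_{j'}|^2$ is independent of $\theta$, and that $\mathsf T_{jj'}$ has the stated value: gravity, vorticity and depth contribute $o(N^3)$. It also follows that the coefficient of $Z^{k_i}$, before taking the resonant part, is
\begin{equation}\label{cpl}
N^3\int_\T\exp\Big(\ii\sum_j(k_i)_j(jx+\Theta_j)\Big)\,b_i\,dx .
\end{equation}
Here $b_i$ is a profile whose value at $\zeta=0$ has a nonzero limit, by Lemma \ref{ladder}$(ii)$.

\smallskip\noindent{\sc Step 4: the edge of the band.}
Put $\varkappa_i:=\sqrt{\sx_{i-1}}+\sqrt{\sy_i}+\sqrt{\sz_i}-\sqrt{\sx_i}>0$. By Lemma \ref{wkb},
\begin{equation}\label{Psi}
\Psi_i(\theta)=\lambda^3\Big(\varkappa_i\sum_{p\in\cS}a_p\sin\theta_p+o(1)\Big)\quad\text{in }C^\infty(\T^\cS).
\end{equation}
The mode $t_i$ adds $N^{1/2}\rho_1(\varkappa_ia_{t_i}\sin\theta_{t_i}+o(1))$ to the phase. So taking the harmonic $\be_{t_i}$ in the angles of $\cT\cup\cE$ produces a factor $N^{1/2}\rho_1(c+o(1))$ with $c\ne0$.

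Keeping the harmonics $\ell_i+\Lambda$ amounts to averaging over the torus $\T_F:=F/(F\cap2\pi\Z^\cS)$. All these harmonics satisfy the momentum relation, so the integration in $x$ only gives a factor $2\pi$. Put $\mu:=N^{7/2}\rho_1\lambda^{-f-2}/{\rm vol}(\T_F)$. The resonant part of \eqref{cpl} then has the stated form, with
\[
F_i(\lambda\Pi_E\theta)=\lambda^{f+2}\int_{\theta+\T_F}e^{\ii(\Psi_i(\vartheta)-\ell_i\cdot\vartheta)}\,\tilde b_i(\vartheta)\,d\vartheta ,
\]
where $\tilde b_i$ converges in $C^\infty$ to a nonzero constant.

Write $\vartheta=\Xi/\lambda\in[-\pi,\pi]^\cS$. By \eqref{edge}, \eqref{Psi} and the oddness of $\Psi_i$, the phase converges, locally in $C^\infty$, to $-\frac{\varkappa_i}6\sum a_p\Xi_p^3$. Since all $a_pp>0$, its derivative in the direction $p\in F$ has size $|\Xi|^2$ on the whole region $|\Xi|\ge1$. All its derivatives of positive order are $O(|\Xi|^2)$ there. Each integration by parts along $p$ therefore gains $|\Xi|^{-2}$.

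It follows that we may insert a cut-off to $|\Xi|\le N^{1/100}$. We obtain $F_i=\sum_{\gamma\in\Gamma}f_i^N(\cdot-\gamma)$ with $\Gamma:=2\pi\lambda\Pi_E\Z^\cS$. The functions $f_i^N$ converge in the Schwartz topology to a nonzero multiple of
\[
\int_{\lim F}\exp\Big(-\frac{\ii\varkappa_i}6\sum_pa_p(X+X'')_p^3\Big)dX'' .
\]
The shift of contour $X''\mapsto X''-\ii p$ makes the integrand Gaussian in $X+X''$. So $R_i$ is analytic. Its integral is a nonzero multiple of $\prod_p\int_\R e^{-\ii\varkappa_ia_px^3/6}dx\ne0$.

Finally, a nonzero vector of $\Pi_E\Z^\cS$ has length at least the inverse of the covolume of $F\cap\Z^\cS$. So the nonzero vectors of $\Gamma$ have length at least $c\lambda\rho^3\ge N^{1/7}$. Its covering radius is $O(\lambda)$. This proves (H2).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

Take $N:=\lceil C_2\e^{-1000}\rceil$ with $C_2$ large, so that $\rho/\e$ is as small as we wish. Put
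\[
A:=\frac{\e\,\sq^{3/4-s}N^{-s}}{2C_1\sqrt\Sigma}\in[N^{-s-1},N^{-s}].
\]

\paragraph{Step 1: the reduced system.}
Let $I_j^0:=2$ for $j=j_0$ and $j=j_i^\pm$, and $I^0_{j_i}:=\sx_n^{-2s}/n$ for $i\ge1$. Consider the plane of actions
\begin{equation}\label{plane}
(y,|Z|^2)=A^2\Big[(\lambda Y,I^0)+\sum_iJ_i(\hat\ell_i,k_i)\Big],\qquad Y\in E,\ J\in\R^n.
\end{equation}
It is invariant under $\cH_2+\cN_4$. The angles conjugate to $(Y,J)$ are $X:=\lambda\Pi_E\theta_\cS$ and $\phi_i:=\hat\ell_i\cdot\theta+k_i\cdot\arg Z$. All the active actions are positive for $J$ near $[0,1]\one$, so $g_i(J):=A^{-4}|Z^{k_i}|$ satisfies (H1).

In the time $\mu A^2t$ the motion is generated by $-(\cH_2+\cN_4)/(\mu A^4)$. By Proposition \ref{nf} this has the form \eqref{KV}, apart from its linear part and from the sign of $F_i$. The matrix $-\mu\sQ$ has the following blocks.
\begin{itemize}
\item The $YY$ block is $\lambda^2h''|_E$. It is at least $c\lambda^2$, by (L2) and because $E\perp\omega_\cS$.
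\item The $JJ$ block is $N^3(Q+o(1))$, since $\hat\ell_i=O(N^{1/2})$.
\item The mixed block is $o(\lambda N^{3/2})$, by \eqref{exp} and because $\sum_j(k_i)_j|j|^{3/2}=o(N^{3/2})$.
\end{itemize}
Since $Q$ is invertible, (H3) holds with $B=20M$. Let $V$ be given by Theorem \ref{drift}.

On the plane \eqref{plane}, $\cH_2$ equals $A^2(\lambda\omega_\cS\cdot Y+\sum D_iJ_i)$ up to a constant. As in Step 4 of Proposition \ref{tune}, we can change $\xi_\cE$ by $O_*(A^2)$ so that the linear part of the reduced Hamiltonian becomes $V\cdot Y$. We carry out the normal form at this new value of $\xi$, keeping the same resonant monomials. The other divisors stay above $\frac12N^{-25m}$, and the coefficients of $\cN_4$ change by $O_*(A^2)$. We count this change as an error.

\paragraph{Step 2: the initial data.}
Given $a=(X,\phi)$, take $y=0$, $|Z_j|^2=A^2I_j^0$ on the active modes, and $Z_j=0$ otherwise. Choose the angles continuously in $a$ so that they reduce to $a$. This defines a smooth datum $u_a$. By Proposition \ref{red},
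\[
\|u_a\|_s\le(1+o(1))AN^s\sqrt\Sigma+O(\rho).
\]
By \eqref{equiv}, its norm in $X^s$ is at most $\e$.

The energy is $O(\rho^2)$, and it controls $\|u\|_{3/4}^2$ as long as $\|u\|_4$ is small. While the $X^s$ norm is at most $K\e$, interpolation and a continuity argument therefore bound the $X^{s-1}$ norm by $c\e$. The constant $c$ is arbitrarily small if $C_2$ is large. By (F2), the solution exists at least until its $X^s$ norm reaches $K\e$.

Suppose, by contradiction, that for no $a$ this happens before
\[
T_*:=N^{m+1}/(\mu A^2)=O_*(A^{-2}).
\]
By uniqueness and compactness, the solutions then depend continuously on $a$ in $C^0([0,T_*],H^{s-1})$.

\paragraph{Step 3: validity of the reduced system.}
Let $\Pi$ be the projection on the modes $|j|\le N^{10}$. We work as long as $|y|\le NA^2$ and $\|\Pi Z\|_0\le NA$. Our assumption gives $\|Z\|_s=O(1)$, so
\[
\|(1-\Pi)Z\|_{10}=O(N^{-10(s-10)})=O(A^8).
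\]
Consider the variables $(\theta,A^{-2}y,A^{-1}\Pi Z)$. The Birkhoff transformation moves them by $O_*(A)$. After this transformation they solve the Hamilton equations of $\cH_2+A^2\cN_4$ with an error $O_*(A^3)$. This error accounts for $\cH_{\ge5}$, the Birkhoff remainder, the modes above $N^{10}$ and the negligible terms.

The normal form conserves each inactive $|Z_j|$, and the components of the actions transverse to the plane \eqref{plane}. In the rescaled variables, the inactive modes and the distance from this plane are $O_*(A)$ at time zero. Up to time $T_*$ they therefore remain $O_*(A)$.

Hence the bounds on $y$ and $\Pi Z$ persist as long as $(Y,J)\in\mathcal D$. In the time $\mu A^2t$, the curve $(X,\phi;Y,J)$ solves the equations of $\mathcal K_V$ with an error $O_*(A)$. After subtracting a constant $O_*(A)$, it starts at $(a;0)$.

We now fix $C_0$. The error is $O(N^{CM-s})$, where $C$ is absolute and $M\le s/C_0$. For $C_0$ large it is at most $N^{-3m}$, and $T_*\le N^{3s}$.

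\paragraph{Step 4: conclusion.}
By Theorem \ref{drift}, one of the solutions reaches $J_n=1/2$. At that time $|Z_{j_n}|^2\ge(\frac12-o(1))A^2$. By Proposition \ref{red} and the smallness of $\rho/\e$, we get $\|u\|_s\ge\frac12AN^s\sx_n^s$. Then \eqref{equiv} and Lemma \ref{ladder}$(i)$ give
\[
\|(\eta,\psi)\|_{X^s}\ge\frac{\e\,\sx_n^s}{4C_1^2\sqrt\Sigma}>K\e ,
\]
a contradiction. So some solution reaches $K\e$, for the first time at some $T\le N^{3s}\le C\e^{-3000s}$. The bound in $X^{s-1}$ was obtained in Step 2. Undoing the rescaling multiplies $T$ by a constant. \qed

\appendix
\section{Interaction coefficients}\label{appA}

We prove Lemma \ref{coeff}. Frequency shifts of this kind were computed in \cite{HGS}; we derive the form that we need. For pure capillary waves in deep water, the expansion of $G(\eta)$ in \cite{CS} gives
\begin{align*}
H_3&=\tfrac12\int\eta\big(\psi_x^2-(|D|\psi)^2\big),\\
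H_4&=\tfrac12\int\big(\eta^2\psi_{xx}|D|\psi+(\eta|D|\psi)\,|D|(\eta|D|\psi)\big)-\tfrac18\int\eta_x^4 .
\end{align*}
Take four linear waves $\eta=A_le^{\ii(k_lx-\omega_lt)}$, $\psi=-\ii\omega_l|k_l|^{-1}\eta$, with $\omega_l^2=|k_l|^3$ and $\sum k_l=\sum\omega_l=0$. For the pair $\{1,2\}$ put $\mathsf k:=k_1+k_2$ and $\mathsf w:=\omega_1+\omega_2$. Through $H_3$ this pair forces the mode $\mathsf k$ by
\[
\eta_t=|\mathsf k|\psi+\ii b_{12}A_1A_2e^{-\ii\mathsf wt},\qquad\psi_t=-\mathsf k^2\eta-a_{12}A_1A_2e^{-\ii\mathsf wt}.
\]
Here $(a_{12},b_{12})=(2\omega_1\omega_2,0)$ if $k_1k_2>0$, and $(a_{12},b_{12})=(0,2|\mathsf k|\omega_2)$ if $k_1k_2<0$ and $|k_2|\le|k_1|$. Solve these equations and substitute in $H_3$. The coefficient of $2\pi A_1A_2A_3A_4$ in the normal form is
\begin{equation}\label{amp}
\begin{aligned}
\mathcal A={}&-3k_1k_2k_3k_4+\sum_{6\text{ pairs}}\omega_1\omega_2\big(|k_1|+|k_2|-|k_1+k_3|-|k_1+k_4|\big)\\
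&+\sum_{3\text{ splittings}}\frac{|\mathsf k|a_{12}a_{34}+\mathsf w(a_{12}b_{34}-b_{12}a_{34})-\mathsf k^2b_{12}b_{34}}{\mathsf w^2-|\mathsf k|^3},
\end{aligned}
\end{equation}
where splittings with $\mathsf k=0$ are omitted.

\smallskip\noindent{\sc Proof of $(i)$.}
Take the waves $\pm(v^2,v^3)$ and $\pm(w^2,w^3)$, with $v=v_j$ and $w=v_q$, and put $t:=w/v$. After division by $v^4w^4$, the first line of \eqref{amp} is $-3+4t+2t^2(1-t^2)$. The splittings with $\mathsf k=v^2+w^2$ and $\mathsf k=v^2-w^2$ give
\[
\frac{4(v^2+w^2)v^6w^6}{(v^3+w^3)^2-(v^2+w^2)^3},\qquad\frac{4w^6(v^2-w^2)^4}{(v^3-w^3)^2-(v^2-w^2)^3}.
\]
The denominators equal $-v^2w^2(3v^2-2vw+3w^2)$ and $w^2(v-w)^2(3v^2+4vw+2w^2)$. Hence $\mathcal A=v^4w^4\Upsilon(t)$. The action of a wave is $4\pi|v||A_1|^2$. For $j=q$ the normal form contains $\frac{2\pi}4\mathcal A|A_1|^4$. These facts give $(i)$.

\smallskip\noindent{\sc Proof of $(ii)$.}
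The first coefficients are $-3,4,-2,-\frac89,\frac{46}{27},0$. For $k\ge5$ we have $\Upsilon_k=4\cdot3^{-k-1}(\mathsf a_k-\mathsf b_k)$, where
\begin{align*}
&\mathsf a_5=-22,\quad\mathsf a_6=-197,\quad\mathsf a_k=-4\mathsf a_{k-1}-6\mathsf a_{k-2},\\
&\mathsf b_k=2U_k,\quad U_0=0,\quad U_1=1,\quad U_k=2U_{k-1}-9U_{k-2}.
\end{align*}
The Lucas number $U_k$ is odd for odd $k$. The quotient $U_{2k}/U_k$ satisfies the same recurrence with initial values $2,2$, so it is congruent to $2$ modulo $4$. Thus ${\rm ord}_2\mathsf b_k=1+{\rm ord}_2k$. By induction ${\rm ord}_2\mathsf a_k\ge\lfloor k/2\rfloor-3$. So for $k\ge6$ the equality $\mathsf a_k=\mathsf b_k$ is possible only in the following cases, where it fails:
\[
\begin{array}{c|ccccccc}
k&6&7&8&9&10&12&16\\\hline
\mathsf a_k&-197&920&-2498&4472&-2900&78328&-1148960\\
\mathsf b_k&460&1118&-1904&-13870&-10604&302680&22783264
\end{array}
\]

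\smallskip\noindent{\sc Proof of $(iii)$.}
By homogeneity take $\sx=1$ and $\sy=\epsilon^2$. Then $\sy-\sz\sim\frac43\epsilon^3$. The four waves are $(1,1)$, $(\sy,\sy^{3/2})$, $(-\sz,\sz^{3/2})$ and $-(\sx',\sx'^{\,3/2})$. Modulo $O(\epsilon^5)$, the first line of \eqref{amp} is $-3\epsilon^4$. The splittings $12|34$, $13|24$ and $23|14$ give $\frac43\epsilon^4$, $-\frac43\epsilon^4$ and $0$. So $\mathcal A=-3\epsilon^4+O(\epsilon^5)$. \qed

\section{Non-resonance conditions}

\begin{lemma}\label{low}{\bf (Low order divisors)}
Let $\sq$ be large. Let $\ell\in\Z^\cP$ with $|\ell|_1\le R$, and let $k$ be an integer vector supported outside $\cP$ with $1\le|k|_1\le2$. If $\ell\cdot p+k\cdot j=0$, then $(\ell+k)\cdot\Omega^0\ne0$. For large $|j|$, uniformly in $\sq$, this divisor has size $|j|^{3/2}$ if $k=\pm(\be_j+\be_{j'})$, and size $|j|^{1/2}$ if $k=\be_j-\be_{j'}$.
\end{lemma}

\begin{proof}
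The last assertion follows from the asymptotics of $\Omega_j^0$, since $k\cdot j$ is bounded. It leaves a finite list of vectors $\nu=\ell+k$, independent of $\sq$.

For each of them $\nu_j+\nu_{-j}\ne0$ for some $j$. Otherwise either $\nu=\pm(\be_j-\be_{-j})$, or $k_{-p}=-\ell_p$ for all $p\in\cP$ with $1\le|\ell|_1\le2$. In both cases the momentum would be nonzero.

Put $\epsilon:=\sq^{-1/2}$. For fixed constants $\tilde g>0$ and $\tilde\gamma$, and up to $O(e^{-c\sq})$,
\[
\Omega_j^0=\sqrt{|j|^3+\tilde g|j|\epsilon^4+\tilde\gamma^2\epsilon^6}+\tilde\gamma\epsilon^3\sgn j .
\]
As polynomials in $\epsilon$, the radicands are non-constant, and non-proportional for distinct $|j|$. They are square-free, because their critical values are positive. So their square roots and $1$ are linearly independent over $\mathbb C(\epsilon)$. Hence $\nu\cdot\Omega^0$ is a nonzero convergent power series in $\epsilon$, up to an exponentially small error. It does not vanish for large $\sq$.
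\end{proof}

In the next lemma $\delta$ denotes the derivative along a direction $\delta\xi\in\R^\cE$. By Proposition \ref{red}$(iii)$, for all $j$,
\begin{equation}\label{var}
\delta\Omega_j=\sgn(j)\sum_{k\le\bar k}\delta c_k\,v_j^{3-k}+O\big(|\delta\xi|\,|v_j|^{2-\bar k}\big),\qquad\delta c_5=0 .
\end{equation}
The constant is uniform in large $\sq$, provided that $|\xi|$ is small depending on $\sq$.

\begin{lemma}\label{trans}{\bf (Non-degeneracy)}
Let $\sq$ be large, then $N$ large, and let $|\xi|=O(\rho^2)$.
\begin{itemize}
\item[$(i)$] The quantities $\delta\omega_p$, for $p\in\cS\cup\cT$, and $\delta c_k$, for $k\le\bar k$ and $k\ne5$, can be prescribed arbitrarily, through a bounded right inverse.
\item[$(ii)$] Let $\nu\ne0$ be an integer vector supported outside $\cS\cup\cT$, with $|\nu|_1\le r$. Let $j_*$ have the least modulus in its support. There is $\delta\xi=O(1)$ such that
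\[
\delta\omega_\cS=0,\qquad\delta D_1=\dots=\delta D_n=0,\qquad|\delta(\nu\cdot\Omega)|\ge c|j_*|^{-3r/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For the limit kernel $T^0$ we have $\pa_{I_q}c_k=\Upsilon_kq^{(3+k)/2}/8\pi$. By (L3) and Lemma \ref{coeff}$(ii)$, for this kernel we can prescribe the quantities in $(i)$ together with $\delta\Omega_j$, $j\in\mathcal Z$, for any set $\mathcal Z$ of at most $r$ further modes. For any fixed finite family of sets $\mathcal Z$, this property persists when $\sq$ is large and $\xi$ is small. Taking $\mathcal Z=\emptyset$ proves $(i)$.

For $(ii)$ we first find a direction with $\delta\omega_{\cS\cup\cT}=0$ and $\delta c_k=0$ for $k\le5$. Let $J_0$ be a large constant.

\smallskip\noindent{\sc Case $|j_*|\ge J_0$.}
Prescribe the $\delta c_k$ by
\[
\sum_k\delta c_kX^k=X^6\prod_{j\in{\rm supp}\,\nu,\ j\ne j_*}(X-1/v_j).
\]
In $\delta(\nu\cdot\Omega)$, the sum in \eqref{var} then contributes only at $j_*$. Since $|1/v_{j_*}-1/v_j|\ge c|v_{j_*}|^{-3}$, this contribution is at least $c|v_{j_*}|^{-3r}$. The remainders are $O(|v_{j_*}|^{-3r-3})$, which is smaller if $J_0$ is large.

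\smallskip\noindent{\sc Case $|j_*|<J_0$.}
Define $J_0<J_1<\dots<J_r$ recursively. There are finitely many nonzero integer vectors $\nu'$ with $|\nu'|_1\le r$, supported in $|j|<J_l$ and outside $\cS\cup\cT$. For each of them there is a direction of size at most $C(J_l)$ with $\delta\omega_{\cS\cup\cT}=0$, $\delta c_k=0$ for $k\le\bar k$, and $\delta(\nu'\cdot\Omega)=1$. By \eqref{var} we can choose $J_{l+1}$ so that $|\delta\Omega_j|\le1/(2r)$ for $|j|\ge J_{l+1}$, in all these directions. The thresholds depend only on $T^0$ and on the uniform constant in \eqref{var}, so they are fixed before $\sq$.

One of the $r$ intervals $[J_l,J_{l+1})$ contains no $|j|$ with $\nu_j\ne0$. Take as $\nu'$ the part of $\nu$ below it. Then $|\delta(\nu\cdot\Omega)|\ge1/2$.

\smallskip
In both cases $\delta D_i=o(1)$, by \eqref{var}. Using $(i)$, we cancel $\delta D_i$ by adding a direction of size $o(1)$ which changes $\omega_\cT$, and fixes $\omega_\cS$ and the $c_k$ with $k\le\bar k$. By \eqref{var} this alters $\delta(\nu\cdot\Omega)$ by $o(|v_{j_*}|^{-3r-3})$.
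\end{proof}

\end{document}
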